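\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\Gabs}{G^{\rm abs}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Decompositions into prescribed $2$-factors]{The exact degree threshold for decompositions into prescribed $2$-factors with few odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n$ be large and let $F$ be a $2$-regular graph on $n$ vertices with $q=o(n)$ odd cycles, in which linearly many vertices lie on cycles of length at least $50$. We prove the following.
\begin{itemize}
\item[(i)] For even $D$ with $n/2<D<n$, all $D$-regular graphs on $n$ vertices decompose into copies of $F$ if and only if $D(n-q)\ge n^2/2-2$.
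\item[(ii)] The inequality remains sufficient if the $2$-factors are not all isomorphic. It also suffices for odd $D>n/2$, when one perfect matching is left over.
\end{itemize}
Under a further condition on the cycle lengths, which cannot be omitted, we also reach $D=\lfloor n/2\rfloor$. The case of Hamilton cycles is the Hamilton decomposition theorem of Csaba, K\"uhn, Lo, Osthus and Treglown, of which we thus obtain a new proof.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and results}

Nash-Williams asked which degree forces a regular graph to split into Hamilton cycles. For large graphs this was answered by Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT}, in a series of papers ending with~\cite{KLO}.

\begin{thm}[\cite{CKLOT,KLO}]\label{thm:old}
If $n$ is sufficiently large and $D\ge\lfloor n/2\rfloor$, then the edges of any $D$-regular graph on $n$ vertices can be partitioned into Hamilton cycles and at most one perfect matching.
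\end{thm}

The same work settles the $1$-factorization conjecture for large graphs, a result recently extended by Chen, Folz and Shan~\cite{CFS}. We strengthen Theorem~\ref{thm:old} by replacing the Hamilton cycles with $2$-factors whose cycle lengths are prescribed.

For complete graphs this is the Oberwolfach problem. It was solved for large $n$ by Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO}, and Keevash and Staden~\cite{KS} allowed an arbitrary list of $2$-factors. For regular graphs of even degree $D$, it was conjectured in~\cite{GJKKO,GKO} that $D\ge(3/4+\eps)n$ suffices for all $2$-factors, and $D\ge(1/2+\eps)n$ for those of large girth. Condon, Kim, K\"uhn and Osthus~\cite{CKKO} found approximate decompositions under such conditions. The closest work to ours is the recent proof of the conjecture by Kang, Methuku and Oviedo (see~\cite{sharp} and the account in~\cite{wreath}).

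These degree bounds contain an error term $\eps n$, so they do not imply Theorem~\ref{thm:old}. Our main result has no error term. As far as we know, it is the first exact threshold for $2$-factors other than Hamilton cycles. Write $\odd(F)$ for the number of odd cycles of $F$.

\begin{thm}\label{thm:main}
For every $\xi>0$ there are $\eta>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $G$ be a $D$-regular graph on $n$ vertices, where $D\ge\lfloor n/2\rfloor$, and let $r:=\lfloor D/2\rfloor$. Let $F_1,\dots,F_r$ be $2$-regular graphs on $n$ vertices, each of which satisfies the following conditions.
\begin{itemize}
\item[(i)] $\odd(F_i)\le\eta n$, and at least $\xi n$ vertices of $F_i$ lie on cycles of length at least $50$.
\item[(ii)] $\odd(F_i)\le1$ or $D(n-\odd(F_i))\ge n^2/2-2$.
\item[(iii)] If $D=\lfloor n/2\rfloor$, then $F_i$ has a cycle such that the other cycles can be split into two groups, each covering at most $(1/2-\xi)n$ vertices.
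\end{itemize}
Then $G$ decomposes into copies of $F_1,\dots,F_r$ and at most one perfect matching.
\end{thm}

A Hamilton cycle satisfies (i)--(iii), so Theorem~\ref{thm:main} contains Theorem~\ref{thm:old}. Condition~(i) holds for every $2$-factor with sufficiently small linearly many cycles, and for every bipartite $2$-factor of girth at least $50$. Condition~(ii) is exactly right.

\begin{cor}\label{cor:exact}
Let $n\ge n_0$, let $F$ satisfy {\rm(i)}, and let $D$ be even with $n/2<D<n$. Then every $D$-regular graph on $n$ vertices decomposes into copies of $F$ if and only if $D(n-\odd(F))\ge n^2/2-2$.
\end{cor}

\begin{proof}
Sufficiency follows from Theorem~\ref{thm:main}. For necessity, let $a:=n/2-1$ if $n\equiv2\pmod4$ and $a:=\lfloor n/2\rfloor$ otherwise. Then $a(n-a)$ is even and at least $n^2/4-1$. By adding a regular graph inside each class, we can extend $K_{a,n-a}$ to a $D$-regular graph. Each of the $D/2$ copies of $F$ covers at most $n-\odd(F)$ edges of $K_{a,n-a}$.
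\end{proof}

Condition~(iii) cannot be omitted. For $n\equiv2\pmod4$, join two cliques of order $n/2$ by a perfect matching. Any copy of the disjoint union of $C_{n/2-1}$ and $C_{n/2+1}$ uses at least four matching edges, and $4r>n/2$.

For $n\equiv1\pmod4$ and $D=(n-1)/2$, take the graph $G_{\rm crit}$ of~\cite{KLO}. It consists of two cliques of order $D$, a vertex $w$ joined to half of each, and a matching of size $r$ between the other halves. Consider a copy of the disjoint union of $C_{D-1}$ and $C_{D+2}$. The longer cycle uses a matching edge. If the copy used no other, this cycle would pass through $w$ and have at least two vertices in each clique, leaving no room for the shorter cycle. So there are at most $r/2$ edge-disjoint copies.

We do not find the exact threshold for $2$-factors violating~(i), such as triangle factors. The constant $50$ is not optimized.

\subsection{Overall structure of the argument}

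As in~\cite{CKLOT}, the graph $G$ is either well connected, or close to two disjoint cliques, or close to a balanced complete bipartite graph. All three cases rest on Lemma~\ref{lem:main}. It decomposes a well connected graph, bipartite or not, into prescribed factors of which small parts are already embedded. This settles the first case directly. In the other two, we first distribute the atypical edges among the factors and then apply the lemma to what remains. Conditions~(ii) and~(iii) are needed only for this distribution.

\subsection{Old and new ingredients}

The exceptional path systems of Section~\ref{sec:extremal}, and their extension by Hall's theorem, follow~\cite{KLO}. Setting aside a graph which can absorb any leftover goes back to the robust decompositions of K\"uhn and Osthus~\cite{KO}. Covering the leftover with edges of a reserved graph is familiar from iterative absorption~\cite{BKLO}. Linear-size absorbers and `fake edges' appear in the refined absorption of Delcourt and Postle~\cite{DP}, and our use of expanders is in the spirit of Montgomery's templates~\cite{Mont}.

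The main new ingredient is an absorber which only ever exchanges a system of short paths for one with the same vertex set, endpoints and lengths. Such exchanges preserve the isomorphism type of every factor. We do not use Theorem~\ref{thm:old}, the regularity lemma or the existence of designs.

\section{Notation and tools}

\subsection{Notation}

We write $|G|$ and $e(G)$ for the order and size of $G$, and $G+H$ and $G-H$ for the addition and deletion of edges. A \emph{path system} is a union of vertex-disjoint paths. Hierarchies such as $a\ll b\ll c$ are read from right to left, and $x=y\pm z$ means $|x-y|\le z$. Inessential rounding is ignored.

\subsection{Tools}

We use the following theorem of Ehard, Glock and Joos.

\begin{thm}[{\cite[Theorem~1.2]{EGJ}}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $k\ge2$ and $\eps:=\delta/(50k^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ non-negative weight functions $f$ on its edges, each with $f(E(\mathcal H))\ge\Delta^{1+\delta}\max f$, there is a matching $\mathcal M$ with $f(\mathcal M)=(1\pm\Delta^{-\eps})f(E(\mathcal H))/\Delta$ for all of them.
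\end{thm}

\begin{cor}\label{cor:nibble}
Fix $k$ and let $n\to\infty$. Let $x$ be a fractional matching in a hypergraph with at most $n^k$ edges, each of size at most $k$. Suppose that the edges through any two vertices have total weight at most $n^{-1/2}$. Given at most $n^k$ functions $f$ from the edges to $[0,k]$, there is a matching $\mathcal M$ with $f(\mathcal M)=(1\pm o(1))\sum_e x(e)f(e)\pm o(n)$ for all of them.
\end{cor}

\begin{proof}
Add $n^{2/3}$ isolated one-vertex edges on which $x$ and all $f$ equal $1$. Put $\Delta:=n^k$, replace each edge $e$ by $\lfloor\Delta x(e)\rfloor$ copies, and enlarge every copy to size $k+1$ with vertices of its own. Apply Theorem~\ref{thm:EGJ} with $\delta:=1/(2k)$.
\end{proof}

By the existence of expanders (see~\cite{HLW}), every finite set $S$ carries a graph $\Gamma(S)$, of maximum degree bounded by an absolute constant, in which every set $W$ with $|W|\le|S|/2$ is left by at least $|W|$ edges. Orient its edges arbitrarily. Regard elements of $S$ as unit vectors, and let $\partial e$ be the head of $e$ minus its tail. An integer vector is \emph{balanced} if its entries sum to zero.

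\begin{prop}\label{prop:flow}
\begin{itemize}
\item[(a)] A balanced vector on $S$ with entries in $[-b,b]$, where $b\in\mathbb N$, is a combination of the vectors $\partial e$, $e\in\Gamma(S)$, with integer coefficients in $[-b,b]$.
\item[(b)] An $S\times S'$ matrix with entries in $\{0,\pm1\}$ and balanced rows and columns is a combination of the matrices $\partial e\otimes\partial e'$, $e\in\Gamma(S)$, $e'\in\Gamma(S')$, with integer coefficients in $[-2,2]$.
\end{itemize}
\end{prop}

\begin{proof}
Part~(a) is the max-flow min-cut theorem. For~(b), write row $u$ as $\sum_{e'}f_u(e')\partial e'$ with $|f_u|\le1$. Then $f:=\sum_uf_u$ is an integer circulation with $|f|\le|S|$. Round $f/|S|$ to an integer circulation, subtract it from $f$ and iterate. This writes $f=\sum_{u\in S}g_u$ with integer circulations satisfying $|g_u|\le1$. The flows $f_u-g_u$ still represent the rows, and they sum to zero. Now apply~(a) to the vector $(f_u(e')-g_u(e'))_{u\in S}$ for each $e'$.
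\end{proof}

We also use the following standard facts.
\begin{itemize}
\item If $\chi'(G)\le r$, then $G$ splits into $r$ matchings whose sizes differ by at most one. We call this an \emph{equitable} splitting.
\item Vizing's adjacency lemma: if $xy$ is an edge of a critical graph with $\chi'=\Delta+1$, then $x$ has at least $\Delta-d(y)+1$ neighbours of degree $\Delta$. See~\cite{SSTF} for both facts.
\item A $3$-uniform hypergraph with $\Omega(n^3)$ edges contains any fixed complete $3$-partite hypergraph~\cite{Erdos}.
\item For fixed even $\ell$, a graph with $\Omega(n^2)$ edges has $\Omega(n^\ell)$ cycles of length $\ell$~\cite{ES}.
\end{itemize}

\section{Hosts and rooted factors}\label{sec:hosts}

Our graphs come with one or two \emph{sides}. Either $V(G)$ is the only side, and it counts as opposite to itself, or $G$ is bipartite and its two non-empty classes are opposite sides. We call an $n$-vertex graph $G$ an \emph{$\alpha$-host} if any two vertices on opposite sides, not necessarily distinct, are joined by at least $\alpha n^2$ walks of length three.

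In an $\alpha$-host, all degrees are at least $\alpha n$, and any two vertices on the same side are joined by at least $\alpha^2n^3$ walks of length four. Deleting at most $\alpha n/20$ vertices and a subgraph of maximum degree at most $\alpha n/20$ leaves an $(\alpha/2)$-host.

A \emph{rooted factor} for $G$ is an $n$-vertex graph $F$ whose components are cycles, isolated vertices and paths of length at least three. Its vertices of degree less than two are its \emph{roots}, and they are identified with distinct vertices of $G$. If $G$ has two sides, then $F$ comes with a bipartition into classes of the same sizes as the sides, which agrees with the sides on the roots. Embeddings of $F$ into $G$ must fix the roots and respect the sides. So the degree $d_F(v)$ of $v\in V(G)$ in the image does not depend on the embedding.

A family of rooted factors \emph{packs} into a graph if its members have edge-disjoint embeddings there. It is \emph{$\eta$-light} if every member has at most $\eta n$ roots and at most $\eta n$ odd cycles, and every vertex is a root of at most $\eta n$ members.

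\begin{lemma}\label{lem:main}
Suppose that $0<1/n\ll\eta\ll\alpha,\xi$. Let $G$ be an $\alpha$-host on $n$ vertices and let $F_1,\dots,F_r$ be an $\eta$-light family of rooted factors. Suppose that
\begin{itemize}
\item[(i)] $\sum_id_{F_i}(v)=d_G(v)$ for every vertex $v$;
\item[(ii)] each $F_i$ has at least $\xi n$ vertices in components of order at least $20$.
\end{itemize}
Then $F_1,\dots,F_r$ pack into $G$, and hence decompose it.
\end{lemma}

\section{Decomposing hosts}

This section proves Lemma~\ref{lem:main}. We first obtain an approximate version, then construct the absorber, and finally combine the two.

\subsection{Approximate decompositions}

\begin{lemma}\label{lem:approx}
Suppose that $0<1/n\ll\eta\ll\alpha,\nu,1/K\le1/2$, and let $p:=(K+1)^{-2}$. Let $G$ be an $\alpha$-host on $n$ vertices whose degrees are all $d\pm\eta n$.
\begin{itemize}
\item[(a)] Every $\eta$-light family of at most $(1-\nu)d/2$ rooted factors packs into $G$.
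\item[(b)] Partition each side into \emph{cells} of size $K$ or $K+1$. There is a spanning subgraph $X$ with no edge inside a cell, at most one edge between any two cells, and $d_X(v)=pd_G(v)\pm n^{2/3}$ for all $v$, such that every $\eta$-light family of at most $(1-\nu)pd/2$ rooted factors packs into $X$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove~(b). The same proof gives~(a) if the cells are single vertices and $p=1$. Choose constants, with $L$ even, such that
\[
\eta\ll1/C\ll1/C_1\ll1/L\ll\gamma\ll c\ll\alpha,\nu,1/K.
\]
Call two vertices \emph{close} if they have at least $\alpha^2n/2$ common neighbours. Counting walks of length four by their middle vertex shows that, for any two vertices on the same side, at least $\alpha^2n/2$ vertices are close to both.

\step{Step 1: weights.}
A \emph{shape} is a path on $L$ vertices or an even cycle on fewer than $L^2$ vertices. For each shape $T$ we construct non-negative weights $\mu_T$ on the copies $Q$ of $T$ in $G$ with the following properties.
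\begin{itemize}
\item[(M1)] The copies through any edge have total weight at most $(1+\gamma)2|T|/(dn)$. Those through any vertex have total weight $(1\pm\gamma)|T|/n$.
\item[(M2)] Each copy has weight at most $C^2n^{-|T|}$. If $T$ is the path, the copies ending at any given vertex have total weight at most $3/n$.
\item[(M3)] If $v\ne w$ are close, the copies in which $w$ has two neighbours, both adjacent to $v$, have total weight at least $\alpha^6|T|/(50n)$.
\end{itemize}
For the path, give every copy weight $2/(nd^{L-1})$. Then (M1)--(M3) follow by counting walks.

Now let $T=C_\ell$. Start by giving every $\ell$-cycle weight $d^{2-\ell}/4$. The \emph{load} of an edge, meaning the total weight of the cycles through it, is then at most $1/2$. Call an edge \emph{slack} if its load is less than $1-\gamma/8$. Increase the weights, by at most $Cn^{2-\ell}$ each, until no further increase is possible without some load exceeding $1-\gamma/8$. Every cycle consisting of slack edges has received the full increase, so there are at most $n^\ell/C$ such cycles. Hence there are at most $n^2/C_1^3$ slack edges, and at most $n/C_1^2$ vertices meet more than $n/L$ of them.

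Treat each such vertex $v$ in turn. Increase the weights of the cycles through $v$, by at most $C_1n^{2-\ell}$ each and for as long as possible, increasing a weight only while both edges of the cycle at $v$ are slack. An edge not containing $v$ gains load at most $\ell C_1/n$ from this, so all final loads are at most $1$.

Suppose that $v$ is afterwards still joined by slack edges to a set $S$ of more than $n/L$ vertices. As $\delta(G)\ge\alpha n$, there are at least $2n^{\ell-1}/C_1$ cycles of length $\ell$ through $v$ in which both neighbours of $v$ lie in $S$. All have received the full increase, so they have total weight at least $2n$. This is impossible. Thus the loads at every vertex sum to $(1\pm\gamma)d$.

Multiply all weights by $2\ell/(dn)$ to obtain $\mu_T$. Then (M1) and (M2) hold. For (M3), let $S:=N(v)\cap N(w)$. We count $\ell$-cycles in which both neighbours of $w$ lie in $S$. If $\ell\ge6$, the host property gives at least $|S|^2d^{\ell-5}\alpha n^2/4$ of them. If $\ell=4$, convexity gives at least $|S|^2\alpha^2n/3$. In both cases their initial weights suffice.

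\step{Step 2: random subgraphs.}
Independently for each pair of cells, select at most one edge between them, each with probability $p$. Let $X$ consist of the selected edges. Put each edge of $X$ into a graph $R$ with probability $\nu/2$, and let $Y:=X-R$ and $p':=(1-\nu/2)p$. For a copy $Q\subseteq Y$ of $T$ let $\mu'_T(Q):=\mu_T(Q)(p')^{-e(Q)}$. With high probability, $X$ has the required degrees and the following hold.
\begin{itemize}
\item The $\mu'_T$ satisfy (M1) and (M2), with $2\gamma$, $p'd$, $C^3$, $4/n$ in place of $\gamma$, $d$, $C^2$, $3/n$.
\item For close $v,w$ in different cells they satisfy (M3), with adjacency to $v$ taken in $R$ and with lower bound $c|T|/n$.
\item $R$ is a $c$-host.
\end{itemize}
Indeed, each quantity concerned is a multiple of a sum of bounded terms, indexed by the choices of $k\ge1$ further vertices besides one or two given ones. (For a given edge, we condition on its lying in $Y$.) Only $O(n^{k-1})$ choices put a further vertex into a cell already in use. For the other choices all edges involved are independent, which gives the claimed expectations. The outcome at a pair of cells affects $O(n^{k-1})$ terms if one of the cells contains a given vertex, and $O(n^{k-2})$ terms otherwise. By the bounded differences inequality, a deviation of $n^{k-1/3}/2$ has probability $\exp(-\Omega(n^{1/3}))$. Fix an outcome with the above properties.

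A \emph{target} is any of the following sets:
\begin{itemize}
\item a side, or a set $N_R(x)$;
\item a set $N_R(x)\cap N_R(y)$ of size at least $cn/2$;
\item for $x,y$ on opposite sides, the set $\{w\in N_R(x):|N_R(w)\cap N_R(y)|\ge cn/2\}$.
\end{itemize}
Every target $S$ has size at least $cn/2$. Let $S[u]$ be the set of vertices in $S$ which are close to $u$. For $v$ on the side containing $S$, let $S\langle v\rangle$ be the set of vertices $u$ which are close to $v$ and satisfy $|S[u]|\ge c^3n$. Double counting gives $|S\langle v\rangle|\ge c^3n$.

\step{Step 3: embedding almost everything.}
Let $F_1,\dots,F_r$ be the given family. We select \emph{pieces} in each $F_i$. Every even cycle on fewer than $L^2$ vertices is a piece. There are at most $n/L^2+2\eta n$ other components. In these we select disjoint subpaths on $L$ vertices, so that each stretch from a piece or root to the next has at least three edges. We can do this so that the pieces miss at most $\gamma n$ vertices of $F_i$.

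Form a hypergraph whose vertices are the pieces, the edges of $Y$ and the pairs $(i,v)$. For each piece $T$ of $F_i$ and each copy $Q\subseteq Y$ of $T$ avoiding the roots of $F_i$, include the edge
\[
\{T\}\cup E(Q)\cup(\{i\}\times V(Q))
\]
with weight $(1-3\gamma)\mu'_T(Q)$. By (M1) and the bound on $r$, this is a fractional matching. By (M2), any two vertices lie in edges of total weight $O(1/n)$. Also by (M2), avoiding the roots costs at most $C^4\eta/n$ of the weight of the copies through any non-root vertex.

A matching in this hypergraph embeds some of the pieces edge-disjointly, and vertex-disjointly within each $F_i$. Every shape has an automorphism exchanging its colour classes, so we may take these embeddings to respect the sides. Call $w$ \emph{inner in $F_i$} if it has degree two in an embedded piece of $F_i$. Say that $v$ \emph{can replace} such a vertex $w$ if both neighbours of $w$ in this piece lie in $N_R(v)$. Corollary~\ref{cor:nibble} gives a matching with the following properties.
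\begin{itemize}
\item[(N1)] At most $10\gamma n$ vertices of each $F_i$ are not embedded.
\item[(N2)] Every vertex is inner in all but at most $10\gamma n$ of the $F_i$.
\item[(N3)] For every $F_i$, every target $S$ and every $v$ on the side containing $S$, the vertex $v$ can replace at least $c^5n$ vertices of $S\langle v\rangle$. Moreover, each $u\in S\langle v\rangle$ can replace at least $c^5n$ vertices of $S[u]$.
\end{itemize}
Here we used polynomially many functions, each counting the relevant vertices of an edge.

\step{Step 4: completing the embeddings.}
Consider the $F_i$ in turn. What is missing consists of whole cycles and of paths of length at least three between embedded vertices. We embed the missing vertices one by one along these, using edges of $R$. It suffices to be able to place the next vertex in any specified target $S$. Indeed, the last two vertices of a path or cycle are placed using the last two kinds of target.

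Choose a vertex $v$, on the side containing $S$, which is not yet used by $F_i$. By (N3), choose $u\in S\langle v\rangle$ which $v$ can replace, and then $w\in S[u]$ which $u$ can replace. Put $v$ in the position of $u$, put $u$ in the position of $w$, and map the next vertex to $w$. This takes at most six edges of $R$.

We require that $u$, $w$ and their neighbours in the pieces are six distinct vertices, and that all new edges are so far unused. We also require that none of these six vertices was involved in an earlier move for $F_i$, or meets $\sqrt\gamma n$ used edges of $R$. By (N1), at most $60\gamma n^2$ edges of $R$ are ever used. By (N2) and the last requirement, no vertex ever meets more than $2\sqrt\gamma n$ of them. So the requirements exclude $O(\sqrt\gamma n)<c^5n$ candidates for $u$ and for $w$, and the process can be completed.
\end{proof}

\subsection{Constructing the absorber}

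A \emph{bundle} is a path system whose paths have length between $1$ and $7$. Two bundles are \emph{equivalent} if they have the same vertex set and there is an isomorphism between them which fixes all endpoints. We index the bundles of a decomposition by \emph{colours}. Two decompositions with the same colours are \emph{equivalent} if corresponding bundles are equivalent.

The first gadget allows $t$ colours to share out $t$ given vertices in any order.

\begin{lemma}\label{lem:selector}
Let $t\ge3$ be odd and $1/n\ll\alpha,1/t,1/m$. Let $S$ be a set of $t$ vertices on one side of an $\alpha$-host $G$ of order $n$. Then $G$ has a subgraph $B$, of order bounded in terms of $t$, in which $S$ is independent and which avoids any $m$ given vertices outside $S$, with the following property. For each bijection $\sigma\colon\mathbb Z_t\to S$, the graph $B$ decomposes into bundles of paths of length two, indexed by $\mathbb Z_t$ and some auxiliary colours, so that
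\begin{itemize}
\item the pairs of endpoints in each bundle do not depend on $\sigma$, and neither does the vertex set of any auxiliary bundle;
\item the bundle of colour $c\in\mathbb Z_t$ has vertex set $W_c\cup\{\sigma(c)\}$, where $W_c$ is disjoint from $S$ and does not depend on $\sigma$.
\end{itemize}
\end{lemma}

We call $B$ a \emph{selector} for $S$.

\begin{proof}
Suppose first that $S$ has $2t$ common neighbours $x_a,y_b$, where $a,b\in\mathbb Z_t$. The paths $x_a\,\sigma(a+b)\,y_b$ decompose the complete bipartite graph between these vertices and $S$. Give such a path colour $2a$ if $a=b$, and the auxiliary colour $(a-b)^*$ otherwise. As $t$ is odd, every auxiliary colour covers all of $S$. So we obtain a selector, which we call \emph{basic}.

In general, let $S=\{a_1,\dots,a_t\}$. Choose a set $\{b_1,\dots,b_t\}$ on the same side which has a basic selector. For each $j$ there are $\Omega(n^3)$ paths of length four from $a_j$ to $b_j$, so the triples of their inner vertices contain a large complete $3$-partite hypergraph. Hence there is a set $P_j$ of $t-1$ vertices such that $P_j\cup\{b_j\}$ has $t-1$ basic selectors and $P_j\cup\{a_j\}$ has one. We choose all new vertices to be distinct and outside the set to be avoided. Let $B$ be the union of all these basic selectors. They share the colours in $\mathbb Z_t$, but each has its own auxiliary colours.

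Given $\sigma$, let $c_j:=\sigma^{-1}(a_j)$. In the first selector give $b_j$ to $c_j$. For each $j$, take a Latin square with columns $\mathbb Z_t$ and symbols $P_j\cup\{b_j\}$ whose first row has $b_j$ in column $c_j$. Use its other rows as the bijections for the selectors of $P_j\cup\{b_j\}$. Use its first row, with $a_j$ in place of $b_j$, for the selector of $P_j\cup\{a_j\}$. Then every colour in $\mathbb Z_t$ receives each vertex of $P_j\cup\{b_j\}$ exactly once, and only $c_j$ receives $a_j$.
\end{proof}

Next we absorb any subgraph with prescribed degrees of a bounded bipartite graph.

\begin{lemma}\label{lem:local}
Suppose that $1/n\ll\alpha,1/m$. Let $G$ be an $\alpha$-host of order $n$, and let $H_0\subseteq H\subseteq G$, where $H$ is bipartite and $|H|\le m$. There is a graph $A_H\subseteq G-H$, of order bounded in terms of $m$, such that the graphs $A_H+H'$ have pairwise equivalent decompositions into bundles. Here $H'$ ranges over all subgraphs of $H$ with the same degrees as $H_0$.
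\end{lemma}

\begin{proof}
Let $H^+,H^-$ be the classes of $H$, chosen inside the sides if $G$ has two. Choose new vertices $z^+$ and $z^-$ on the sides opposite to $H^+$ and $H^-$. Join each $u\in H^\pm$ to $z^\pm$ by $d_{H_0}(u)$ paths of length three, all with distinct new inner vertices. Together with any $H'$, these paths decompose into $e(H_0)$ paths of length seven from $z^+$ to $z^-$, each with an edge of $H'$ in the middle. Give these distinct colours. It remains to make the vertex set of each colour independent of $H'$.

Treat each side separately. Let $U$ be the set of vertices on that side which lie in $H$ or on the new paths, other than $z^\pm$. Form the matrix with rows indexed by the colours and columns by $U$, whose entry at $(c,v)$ is $0$ if $v$ lies on the path of colour $c$, and $1$ otherwise. Its row and column sums do not depend on $H'$. Add zero rows and columns to obtain an $s\times s$ matrix $Y(H')$, with $s$ odd. If $J$ is the all-ones matrix, then every row and column of
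\[
\begin{pmatrix}Y(H')&J-Y(H_0)&0\\ J-Y(H_0)&Y(H_0)&0\\0&0&J\end{pmatrix}
\]
sums to $s$. Index the extra rows by new colours, and the extra columns by new vertices on the same side.

Add $s$ selectors for the set of $3s$ column vertices. They share the $3s$ row colours, and they otherwise use new vertices and colours. By K\"onig's theorem the matrix is a sum of $s$ permutation matrices. Use these as the bijections for the selectors. Then each original colour covers each vertex of $U$ exactly once, and all other incidences between colours and vertices are independent of $H'$. Let $A_H$ consist of all the new paths and selectors.
\end{proof}

We now connect these gadgets by means of Proposition~\ref{prop:flow}.

\begin{lemma}\label{lem:absorber}
There is an absolute constant $M$ such that the following holds whenever $1/n\ll1/K\ll\alpha$. Let $G$ be an $\alpha$-host of order $n$ whose sides are partitioned into cells of size $K$ or $K+1$. Let $X_0\subseteq X\subseteq G$, where $\Delta(X)\le n/K^2$ and $X$ has no edge inside a cell and at most one edge between any two cells. Then there is a graph $\Gabs\subseteq G-X$ with $\Delta(\Gabs+X)\le n/\sqrt K$ such that the graphs $\Gabs+X'$ have pairwise equivalent decompositions into bundles of order at most $M$. Here $X'$ ranges over all subgraphs of $X$ with the same degrees as $X_0$.
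\end{lemma}

\begin{proof}
All implicit constants in this proof are absolute.

\step{Step 1: generating $X_0-X'$ by squares.}
Let $V^+,V^-$ be opposite sides, possibly equal. Choose two distinct vertices in each cell, and let $\pi^+(v),\pi^-(v)$ be those in the cell of $v$.

Regard $X_0-X'$ as a signed graph. Its signed degrees vanish, so it splits into alternating closed trails. Orient the edges of each trail alternately forwards and backwards, from $V^+$ to $V^-$ if there are two sides. The signs then form a $V^+\times V^-$ matrix $Z$ with balanced rows and columns. Apply the identity
\[
u\otimes v=u\otimes(v-\pi^-v)+(u-\pi^+u)\otimes\pi^-v+\pi^+u\otimes\pi^-v
\]
to each entry of $Z$. We use Proposition~\ref{prop:flow}(a) on the first term, for each $v$, and on the second term, for each $u$. We use Proposition~\ref{prop:flow}(b) on the third. All entries involved lie in $\{0,\pm1\}$, as two cells are joined by at most one edge of $X$. It follows that $Z$ is a combination, with integer coefficients in $[-2,2]$, of the following matrices:
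\begin{itemize}
\item $\partial e\otimes(v-\pi^-v)$, for $v\in V^-$ and $e\in\Gamma(N_X(v))$;
\item $(u-\pi^+u)\otimes\partial e$, for $u\in V^+$ and $e\in\Gamma(\pi^-N_X(u))$;
\item $\partial e\otimes\partial e'$, for $e\in\Gamma(\pi^+V^+)$ and $e'\in\Gamma(\pi^-V^-)$.
\end{itemize}
Discard the zero matrices and forget orientations. Each matrix becomes a \emph{square}: a $4$-cycle on four distinct vertices, with alternating signs, whose pairs need not be edges of $G$. Let $\mathcal S$ be the list containing two copies of each square and two copies of its negative. This list does not depend on $X'$, and for each $X'$ there is a sublist $\mathcal S'$ with
\begin{equation}\label{eq:squares}
X_0-X'=\sum_{S\in\mathcal S'}S.
\end{equation}
The list has $O(n^2/K^2)$ members. Each vertex lies in $O(n/K)$ of them, and each pair is a signed pair of $O(1)$ of them.

\step{Step 2: fake edges.}
For each $S\in\mathcal S$ and each of its four pairs $e=uv$, choose a path $P_{S,e}=uxyv$ in $G-X$. Call $\{ux,yv\}$ its \emph{outer half} and $\{xy\}$ its \emph{inner half}. We require these paths to be edge-disjoint. We also require that the four paths for $S$ form a $12$-cycle $H_S$, and that the paths for the same pair $e$ are internally disjoint. For each pair $e$ that lies in a square or in $X$, let $H_e$ be the union of the paths for $e$, together with $e$ itself if $e\in X$. All $H_S$ and $H_e$ are bipartite and have bounded order.

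Given $X'$, define $H'_S\subseteq H_S$ and $H'_e\subseteq H_e$ as follows. If $S\notin\mathcal S'$, then $H'_S$ takes the outer halves for the positive pairs of $S$ and the inner halves for the negative pairs. If $S\in\mathcal S'$, it takes the opposite halves. The graph $H'_e$ takes all remaining halves of the paths for $e$, and it takes $e$ if $e\in X'$. These graphs partition the edges of $X'$ and of all the paths.

Each $H'_S$ is a perfect matching of $H_S$. In $H'_e$, the inner vertices of the paths have degree one. Compared with the case $X'=X_0$, $\mathcal S'=\emptyset$, the degree of each end of $e$ changes by
\[
1_{X'}(e)-1_{X_0}(e)+\sum_{S\in\mathcal S'}S(e),
\]
which is zero by~\eqref{eq:squares}. So the degrees of $H'_S$ and $H'_e$ do not depend on $X'$. Apply Lemma~\ref{lem:local} to every $H_S$ and $H_e$, with separate colours. Let $\Gabs$ be the union of all the paths and all the resulting graphs.

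\step{Step 3: edge-disjointness.}
Choose the paths and then the graphs from Lemma~\ref{lem:local} one at a time. Avoid all edges used before, and avoid all vertices already chosen as new vertices more than $n/K$ times. Only $O(n/K)$ vertices are excluded, and the used edges have maximum degree $O(n/K)$. So each choice is made in an $(\alpha/2)$-host, and $\Delta(\Gabs+X)\le n/\sqrt K$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Choose $\eta\ll\nu\ll1/K\ll\alpha,\xi$. All degrees of $G$ are $2r\pm2\eta n$. Apply Lemma~\ref{lem:approx}(b) with $\nu^{1/3}$ and $1/3$ in place of $\eta$ and $\nu$ to obtain $X$. Its degrees are $2pr\pm\eta n$. By taking a random half of its edges, find $X_0\subseteq X$ with degrees $pr\pm\eta n$. Let $\Gabs$ be given by Lemma~\ref{lem:absorber}. Partition $[r]$ into $I_1,I_2,I_3$ with $|I_1|=\alpha n/50$ and $|I_3|=pr/2+\nu n$.

We twice use the following procedure. Let $I\subseteq[r]$ and $\eta\le\theta\ll|I|/n,\xi,1/M$. Suppose we are given edge-disjoint bundles of order at most $M$ whose union has maximum degree at most $\theta n$. Assign each bundle to some $F_i$, $i\in I$, which has so far received fewer than $\sqrt\theta n$ vertices, and whose roots and earlier bundles it avoids. This is possible since at most $M(\theta+\eta)n+\sqrt\theta n$ indices are excluded.

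By~(ii), $F_i$ has at least $\xi n/40$ disjoint subpaths on $20$ vertices. Identify each path assigned to $F_i$ with a central part of its own such subpath, respecting the sides, and delete its edges from $F_i$. This gives a $2\sqrt\theta$-light family of rooted factors. We call this \emph{planting} the bundles.

First plant the bundles of $\Gabs+X_0$ in the factors indexed by $I_1$, with $\theta=K^{-1/2}$. Pack the resulting rooted factors into $G-\Gabs-X$ by Lemma~\ref{lem:approx}(a). The unused edges of $G-\Gabs-X$ form an $(\alpha/2)$-host in which every vertex $v$ has degree
\[
d_G(v)-\sum_{i\in I_1}d_{F_i}(v)-\bigl(d_X(v)-d_{X_0}(v)\bigr)=2|I_2|+2\nu n\pm6\eta n.
\]
So Lemma~\ref{lem:approx}(a) packs the factors indexed by $I_2$ into this host. What is left of it has maximum degree at most $3\nu n$. Plant these edges, each as a bundle by itself, in the factors indexed by $I_3$, and pack the resulting rooted factors into $X$. Let $X'$ be the part of $X$ not used in this last packing.

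We have now embedded all the $F_i$. Together they cover each edge outside $X$ once, and in addition they cover $X_0$ and $X-X'$. By~(i), $X'$ has the same degrees as $X_0$. Replace each bundle of $\Gabs+X_0$ by the equivalent bundle of $\Gabs+X'$. Every factor remains embedded, and now each edge of $G$ is covered exactly once.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:extremal}

Choose $1/n\ll\eta\ll\alpha\ll\eps\ll\xi$, where we may assume that $\xi$ is small. In this section $O(1)$ may depend on $\eps$. If $G$ is an $\alpha$-host with one side, we delete a perfect matching when $D$ is odd (using Dirac's theorem) and apply Lemma~\ref{lem:main}. So assume that $G$ is not such a host.

\subsection{Exceptional edges and layouts}

Note that every set $S$ of vertices satisfies
\begin{equation}\label{eq:cut}
e_G(S,V(G)\setminus S)\ge|S|(D+1-|S|).
\end{equation}

\begin{prop}\label{prop:structure}
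There is a partition $A,B$ of $V(G)$ with $|A|,|B|,D=n/2\pm\eps^2n$ such that either $H:=G[A,B]$ or $H:=G[A]+G[B]$ satisfies $e(H)\le\eps^3n^2$ and $\Delta(H)\le r$.
\end{prop}

\begin{proof}
There are neighbourhoods $S,T$ with fewer than $\alpha n^2$ adjacent pairs in $S\times T$. If $|S\cap T|\le\sqrt\alpha n$, then $S\cup T$ misses at most $\sqrt\alpha n+1$ vertices, and at most $2\sqrt\alpha n^2$ edges leave $S$. Otherwise some vertex of $S\cap T$ has at most $2\sqrt\alpha n$ neighbours in $S\cup T$. Then $D\le|S\cup T|\le n-D+2\sqrt\alpha n$, so $|S\setminus T|\le2\sqrt\alpha n+1$ and $e(S)\le3\sqrt\alpha n^2$. By regularity, $e(V(G)\setminus S)\le e(S)+n$.

In both cases $D\le n/2+\sqrt\alpha n$, and the partition $S,V(G)\setminus S$ gives the bound on $e(H)$. As long as some vertex has degree more than $D/2$ in $H$, move it to the other class. This decreases $e(H)$. The class sizes stay in the required range, by~\eqref{eq:cut} in the first case and by $e(A)-e(B)=(|A|-|B|)D/2$ in the second.
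\end{proof}

We refer to these as the \emph{two cliques case} and the \emph{bipartite case}. Let $V_0:=\{w:d_H(w)\ge\eps n\}$ and $h:=|V_0|$. Then
\begin{equation}\label{eq:h}
h\le2e(H)/(\eps n)\le2\eps^2n\qquad\text{and}\qquad h^2\le4\eps\,e(H).
\end{equation}

Suppose that $D$ is odd. In the two cliques case, choose one edge of $H$ if $|A|$ is odd, and none otherwise. In the bipartite case, assume that $s:=|A|-|B|\ge0$ and choose $s/2$ disjoint edges in $G[A]$. These exist by Vizing's theorem, as $e(A)\ge sD/2$. Extend the chosen edges to a perfect matching using edges of $G-H$: cover $V_0$ greedily, and then use the fact that the remaining graphs are almost complete or almost complete bipartite. Delete this matching.

For either parity of $D$, let $G_1$ and $H_1$ be what remains of $G$ and $H$. So $G_1$ is $2r$-regular. Every vertex outside $V_0$ is adjacent in $G_1$ to all but $2\eps n$ vertices of its own class in the two cliques case, and of the other class in the bipartite case.

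We will distribute the edges of $H_1$ and of $G_1[V_0]$ among graphs $J_1,\dots,J_r$. The next lemma then takes care of the other edges at $V_0$.

\begin{lemma}\label{lem:extend}
Let $J_1,\dots,J_r\subseteq G_1$ be edge-disjoint graphs of maximum degree at most two and order at most $\eps n$ which cover $H_1$ and $G_1[V_0]$. Suppose that each vertex outside $V_0$ lies in at most $2\eps n$ of them, and that each $w\in V_0$ meets at least $n/5$ uncovered edges. Then the uncovered edges at $V_0$ can be distributed among the $J_i$ so that every $w\in V_0$ has degree two in every $J_i$, and so that each added edge leads to a new vertex of its $J_i$.

In the bipartite case, suppose that the $J_i$ use no edges of $G_1-H_1$ which avoid $V_0$. Then we may also specify any components $wa\in H_1$ of the $J_i$, with $w\in V_0$ and $a\notin V_0$, and have each completed to a triangle.
\end{lemma}

\begin{proof}
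Consider each $w\in V_0$ in turn. Create $2-d_{J_i}(w)$ slots for each $i$. The number of slots equals the number of uncovered edges $wx$. Such an edge is suitable for a slot of $J_i$ if $x\notin V(J_i)$ and, where a triangle on $wa$ is requested, $xa$ is an unused edge of $G_1$. Each edge is unsuitable for at most $10\eps n$ slots, and each slot for at most $10\eps n$ edges. By Hall's theorem we can match edges to suitable slots. Add the edges accordingly, together with the requested edges $xa$.
\end{proof}

A \emph{layout} of $J_i$ in $F_i$ identifies $J_i$ with a subgraph of $F_i$ and labels the vertices of $F_i$ by $A$ and $B$, so that the following hold.
\begin{itemize}
\item[(L1)] Vertices of $J_i$ are labelled by their classes, and exactly $|A|$ vertices are labelled $A$.
\item[(L2)] Edges of $F_i-J_i$ join equal labels in the two cliques case, and different labels in the bipartite case.
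\item[(L3)] Every non-trivial path component of $F_i-J_i$ has length at least three.
\item[(L4)] At least $\xi n/10$ vertices of each label lie in components of $F_i-J_i$ of order at least $20$.
\end{itemize}

It suffices to find edge-disjoint graphs $J_1,\dots,J_r$ with layouts, which cover $H_1$ and all edges of $G_1$ at $V_0$, such that each has order at most $4\eps n$ and each vertex outside $V_0$ lies in at most $4\eps n$ of them. Indeed, delete $V_0$ and the edges of all $J_i$ from $G_1$. What remains consists of two $(1/100)$-hosts with one side each, or of one such host with two sides. The graphs $F_i-J_i$ without $V_0$, split by label in the two cliques case, form $10\eps$-light families of rooted factors with the correct degrees. So Lemma~\ref{lem:main} completes the decomposition.

A \emph{window} is a subpath of $F_i$ on $50$ vertices. Disjoint windows can cover at least half of any cycle of length at least $50$.

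\subsection{The two cliques case}

Let $k:=4$ if $D>n/2$ and $k:=2$ otherwise. The number $m:=e(H_1)$ is even, since $G_1$ has even degrees. Applying~\eqref{eq:cut} to the smaller class gives
\begin{equation}\label{eq:m}
m\ge2r\ \text{ if }k=2,\qquad m\ge4r-2\ \text{ if }k=4.
\end{equation}

\subsubsection{Step $1$: Finding layouts}

Number the vertices of $F_i$ by $1,\dots,n$, going along one cycle after another. Call $b$ a \emph{break} if $[b]$ is a union of cycles. By Theorem~\ref{thm:main}(i), we can order the cycles so that all numbers in $n/2\pm\xi n/3$ lie on cycles of length at least $50$. If $k=2$, then by Theorem~\ref{thm:main}(iii) we can put all these numbers on one cycle.

A path of a path system $J$ is \emph{crossing} if it has one end in each class. Let $A_J$ consist of the inner vertices of those paths of $J$ which have an end in $A$, together with all vertices of $A$ which are not inner vertices of any path of $J$.

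\begin{lemma}\label{lem:layout}
Let $J$ be a path system of order at most $2\eps n$. Suppose that it has $2j$ crossing paths, each of length at most $5$, and that its other paths have length at most $12$. Then $J$ has a layout in $F_i$ in each of the following cases:
\begin{itemize}
\item[(a)] $j\ge2$;
\item[(b)] $j=1$, and $|A_J|$ has distance at least $12$ from every break;
\item[(c)] $j=0$, and $|A_J|$ is a break.
\end{itemize}
\end{lemma}

\begin{proof}
In cases (b) and (c), let $x:=|A_J|$. In case~(a), choose $x$ at distance at least $12$ from every break such that $0\le|A_J|-x-12(j-1)\le24$. Fix disjoint windows covering at least $\xi n/7$ vertices of $[x]$ and at least $\xi n/7$ vertices outside $[x]$, each window lying entirely inside or outside $[x]$.

Let $S:=[x]$. In case~(a), add $j-1$ subpaths with between $12$ and $36$ vertices to $S$, each in the middle of its own window outside $[x]$, so that $|S|=|A_J|$. Now exactly $2j$ edges of $F_i$ leave $S$. They cut the cycles containing them into arcs, which have at least $12$ vertices if they lie in $S$, and at least $7$ otherwise.

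Place one crossing path on each of these edges, with only its end in $B$ lying outside $S$. Place every other path in the middle of its own unused window, inside $S$ if its ends are in $A$ and outside $S$ otherwise. Label the remaining vertices $A$ if they lie in $S$, and $B$ otherwise. Then (L1)--(L3) hold, and the unused windows give (L4).
\end{proof}

Call a path system \emph{good} if its paths have length at most three and its number of crossing paths is even and at least $k$. Lemma~\ref{lem:extend} does not change the number of crossing paths, and it adds at most one edge at each end of a path. So a good system, once extended, has a layout in any $F_i$.

\subsubsection{Step $2$: Constructing good systems}

We use two observations.
\begin{itemize}
\item[(O1)] Let $H'\subseteq H_1$ have an even number of edges, with $e(H')\ge kr'$ and $\Delta(H')\le r'$. Then $H'$ splits into $r'$ good systems of size $e(H')/r'\pm2$, at least half of which are matchings.
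\end{itemize}
To see this, use K\"onig's theorem to split $H'$ equitably into $r'$ matchings. Pair up those of odd size, and in each pair move one edge from the first matching to the second. The second had at least $k+1$ edges, and its number of crossing paths changes by exactly one.

Let $E_0$ be the set of edges of $G_1[V_0]$ which are not in $H_1$. Call a system \emph{free} for an edge $ww'$ inside $V_0$ if it currently has no edge inside $V_0$ at $w$ or at $w'$. All but at most $2h$ systems are free for a given edge.
\begin{itemize}
\item[(O2)] Suppose that edges of $E_0$ are added to a matching in $H_1$, each at a time when the system is free for it. Then all paths keep length at most three, and each addition lowers the number of crossing paths by zero or two.
\end{itemize}

\step{Case 1: $m\ge100r$.}
Apply (O1) to $H_1$ with $r'=r$. Add the edges of $E_0$ to the matchings as in (O2), giving each matching at most $m/(4r)$ of them. This is possible because $(r/2-2h)\lfloor m/(4r)\rfloor\ge m/15>h^2$ by~\eqref{eq:h}. All systems remain good.

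\medskip
From now on assume that $m<100r$. Then $h=O(1)$, and \eqref{eq:cut} gives $|A|,|B|=D\pm O(1)$. Call an edge of $H_1$ \emph{low} if it avoids $V_0$, and let $m^*$ be the number of low edges. Put $a:=|A\setminus V_0|$ and $b:=|B\setminus V_0|$. As $a+b=n-h$, we have
\[
2m^*\ge a(D+1-a)+b(D+1-b)-hD-2=D(2D+2-n)-O(1).
\]
Hence
\begin{equation}\label{eq:low}
m^*\ge(k-1)r-O(1).
\end{equation}
The low edges have maximum degree less than $\eps n$. So for each edge of $E_0$ we can reserve its own matching of $k$ low edges. We call the edge together with this matching a \emph{package}.

\step{Case 2: $kr+k|E_0|\le m<100r$.}
Apply (O1) with $r'=r$ to the unreserved edges of $H_1$. Add each package to a different matching which is free for its edge in $E_0$ and avoids the ends of its low edges. Only $8\eps n+O(1)$ matchings are excluded each time. By (O2), all systems remain good.

\step{Case 3: $m<\min\{kr+k|E_0|,100r\}$.}
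Let each package be a good system by itself. By~\eqref{eq:low},
\begin{equation}\label{eq:sum}
\sum_{w\in V_0}d_H(w)\le r+O(1).
\end{equation}
In particular, $\Delta(H_1)\le r-\eps n/2$ unless $h=1$. If $h=1$, then $E_0=\emptyset$. So if $k=2$, then by~\eqref{eq:m} we can apply (O1) to the unreserved edges of $H_1$ with $r'=r-|E_0|$.

Suppose that $k=4$. Now $H_1$ may be two edges short of what (O1) requires, so we construct $J_1$ and $J_2$ separately. Initially both are empty, except that if $V_0=\{w\}$, then $J_2$ consists of two edges of $H_1$ at $w$. For $i=1,2$, let $b_i$ be a break of $F_i$ nearest to $|A_{J_i}|$, and let $t:=|A_{J_i}|-b_i$. We add the following to $J_i$, using unused edges and new vertices outside $V_0$.
\begin{itemize}
\item If $|t|\ge12$, add two disjoint low edges.
\item If $0<t<12$, add a path whose ends lie in $B$ and whose $t$ inner vertices lie in $A$.
\item If $-12<t<0$, do the same with the classes exchanged and $|t|$ inner vertices.
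\item If $t=0$, add nothing.
\end{itemize}
Lemma~\ref{lem:extend} will not change $A_{J_i}$, so Lemma~\ref{lem:layout}(b) or~(c) will provide a layout.

We check that the required paths exist, say for $t>0$. If $t=1$, use~\eqref{eq:low}: there are at least $|A|+n/5$ low edges, so some vertex of $A$ meets two available ones. Let $t\ge2$. Since $m\le4r+O(1)$, inequality~\eqref{eq:cut} shows that both classes have at least $D-1$ vertices. As $n\le2D-1$, both have at most $D$. So every vertex meets an edge of $H$. By~\eqref{eq:sum}, at least $n/6$ vertices of $A$ meet an available low edge. Choose one such edge $uy$ with $u\in A$. Choose another, $u'y'$, where $u'\in A$ is joined to $u$ by an unused edge and is not adjacent to $y$. Finally, join $u$ to $u'$ by a path on $t$ vertices in $A\setminus V_0$.

Together, $J_1$ and $J_2$ use an even number of edges of $H_1$, and at most six. Put $r':=r-|E_0|-2$. By~\eqref{eq:m}, at least $4r'$ edges of $H_1$ remain. Their maximum degree is at most $r'$; for $h=1$ this is ensured by the two edges at $w$ in $J_2$. So (O1) provides the remaining systems.

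\medskip
In each of the three cases, every system has at most $2m/r+h+O(1)$ edges, and the hypotheses of Lemma~\ref{lem:extend} hold. Applying that lemma and then Lemma~\ref{lem:layout} completes the two cliques case.

\subsection{The bipartite case}

Assume that $s=|A|-|B|\ge0$. Then $e_{H_1}(A)-e_{H_1}(B)=sr$. Let $q:=\max_i\odd(F_i)$. The numbers $s$, $q$ and $\odd(F_i)$ all have the parity of $n$. Define the \emph{surplus}
\[
S:=e(H_1)-qr=(s-q)r+2e_G(B),
\]
which is an even integer.

\subsubsection{Step $1$: Estimating the surplus}

Call an edge of $G_1[V_0]$ \emph{bad} if it is not in $H_1$, or if both of its ends have degree at least $0.9r$ in $H_1$. The ends of any other edge of $G_1[V_0]$ have degrees summing to at least $2.1r$ in $G_1-H_1$. So they have at least $r/20$ common neighbours in the other class.

\begin{lemma}\label{lem:surplus}
We have $S\ge0$. If there is a bad edge, then $S\ge200h^2$. If there is a bad edge in $H_1$, then $S\ge0.7r$.
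\end{lemma}

\begin{proof}
Suppose that $q\ge2$. Let $z$ be the number of pairs in $A\times B$ which are not adjacent in $G$. Each $w\in V_0$ lies in at least $d_H(w)-2\eps^2n$ of them. By Theorem~\ref{thm:main}(ii),
\[
sD/2+2e_G(B)=e(H)=Dn/2-|A||B|+z\ge qD/2+z-1.
\]
Multiplying by $2r/D\le1$ gives
\[
S\ge\frac{2r}{D}(z-1)\ge0.4\sum_{w\in V_0}d_H(w)-1.
\]
As $S$ is even and $h\le2\eps^2n$, all three claims follow.

Suppose that $q\le1$. Then $q\le s$, so $S\ge2e_G(B)\ge0$. Also $S\ge e(H_1)-r$. A bad edge in $H_1$ gives $e(H_1)\ge1.8r-1$, and so $S\ge0.7r$. Any other bad edge has an end in $B\cap V_0$, and so gives $S\ge\eps n$. Finally, $e(H)\le2e(H_1)\le2(S+r)$. By~\eqref{eq:h}, either $S\ge r$ and $h^2\le16\eps S$, or $h=O(1)$. This proves the second claim.
\end{proof}

\subsubsection{Step $2$: Distributing the exceptional edges}

We have $\chi'(H_1)\le r$. Otherwise $H_1$ would contain a critical graph of maximum degree $r$. By the adjacency lemma, all its degrees would exceed $r-h$. So it would lie inside $V_0$, which is impossible as $h<r$.

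Split $H_1[A]$ and $H_1[B]$ equitably into $r$ matchings each, and combine these in order of size. We obtain matchings $J_1,\dots,J_r$ with
\begin{equation}\label{eq:balance}
e_{J_i}(A)-e_{J_i}(B)=s.
\end{equation}
The integers $c_i:=(e(J_i)-q)/2$ differ by at most one and sum to $S/2$. So they are non-negative.

We now handle the bad edges $ww'$ one at a time. For each, we choose a system $J_j$ which is free for $ww'$ and has been chosen fewer than $c_j$ times.
\begin{itemize}
\item If $ww'\notin H_1$, add $ww'$ to $J_j$.
\item If $ww'\in H_1$, then it is a component of some $J_i$. We also require that $J_j$ contains an edge $wx\in H_1$ with $x\notin V_0\cup V(J_i)$. Exchange $ww'$ and $wx$ between $J_i$ and $J_j$.
\end{itemize}
Such a $j$ exists by Lemma~\ref{lem:surplus}. Indeed, fewer than $h^2\le S/200$ choices have been made. In the first case at most $2h$ indices are excluded, and their $c_j$ sum to at most $2h(S/(2r)+1)\le S/50$. In the second case, the edges of $H_1$ from $w$ to the outside of $V_0$ lie in distinct systems. So at most $0.11r$ indices are excluded, and their $c_j$ sum to at most $0.11(S/2+r)\le S/4$.

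These operations preserve~\eqref{eq:balance}, and all paths keep length at most three. Count the components which consist of a single edge of $H_1$, other than a bad edge already handled. Each operation lowers this count by at most two in $J_j$, and leaves it unchanged in all other systems. So in the end each $J_i$ has at least $q$ components which are single edges of $H_1$ and are not bad. Assign a different one of these to each odd cycle of $F_i$.

If an edge assigned to a triangle lies inside $V_0$, complete it to a triangle in $J_i$. For this we use two unused edges to a common neighbour outside $V_0\cup V(J_i)$ in the other class. Next apply Lemma~\ref{lem:extend}, requesting a triangle for every edge which is assigned to a triangle and has exactly one end in $V_0$. Each assigned edge now lies in a triangle, or in a path of length at most three with both ends outside $V_0$.

If such a path is exactly two edges shorter than the cycle to which it is assigned, then its ends lie in the same class. Close it up by two unused edges of $G_1-H_1$, through a new vertex outside $V_0$. At most $\eta n^2$ such vertices are needed, so greedily we can avoid using any vertex more than $\eps n$ times. Each $J_i$ now has order at most $4\eps n$, and each vertex outside $V_0$ lies in at most $4\eps n$ of the $J_i$.

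\subsubsection{Step $3$: Finding layouts}

Place each assigned component of $J_i$ on its odd cycle of $F_i$. It either fills the cycle or leaves at least three of its edges. All other components are paths of length at most five. By~\eqref{eq:balance}, an even number of them contain an odd number of edges of $H_1$, and we pair these up.

By Theorem~\ref{thm:main}(i), there are at least $\xi n/101$ disjoint windows which avoid the assigned components. Give each pair, and each remaining path, a window of its own. Now every cycle of $F_i$ is to contain a number of edges of $H_1$ congruent to its length modulo two.

Go round each cycle, starting at its assigned component if it has one, and otherwise at one of its paths if there is any. Keep the label along edges of $H_1$ and change it along all other edges. Place each further path inside its window, with at least five vertices between it and the ends of the window or its partner. Shift it by one position if necessary, so that its vertices receive their correct labels. By the parity condition, the labelling is consistent around each cycle.

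Counting degrees in $F_i$ shows that the labels $A$ outnumber the labels $B$ by $e_{J_i}(A)-e_{J_i}(B)=s$. So (L1)--(L3) hold, and the unused windows give (L4). This completes the bipartite case, and with it the proof of Theorem~\ref{thm:main}.\qed

\end{document}
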